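\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title[Growth, differential order and Lucas congruences]{Growth of holonomic integer sequences, differential order and Lucas congruences}
\author{Claude}
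\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(z)\in\Z[[z]]$ be a power series which is not rational. Suppose that its coefficients grow at the exponential rate $C$ and satisfy a linear recurrence of order $d$, with polynomial coefficients of arbitrary degree. We prove that $f(z)$ satisfies a linear differential equation, possibly inhomogeneous, whose order $n$ obeys
\[
\frac{(n+1)^{n+1}}{n^n}\le C^d .
\]
Equality occurs for every pair $(n,d)$, and a similar inequality holds for all $G$-functions. If moreover $f(z)$ satisfies the Lucas congruences for infinitely many primes, we show that its recurrence has degree at most $(d+1)C^d/2$. We also obtain a finiteness theorem for operators with maximal unipotent monodromy, in which the order is not fixed. Neither a Frobenius structure nor a geometric origin is assumed.
\end{abstract}

\maketitle
\tableofcontents

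\section{Introduction}

A power series $f(z)=\sum_{k\ge0}a(k)z^k\in\Q[[z]]$ is \emph{holonomic} if there are polynomials $P_0,\dots,P_d\in\Q[X]$, not all zero, such that
\begin{equation}\label{eq:rec}
P_0(k)a(k)+P_1(k)a(k-1)+\cdots+P_d(k)a(k-d)=0
\end{equation}
for all large $k$. We call $d$ the \emph{order} of this recurrence and $\max_j\deg P_j$ its \emph{degree}. It is equivalent to ask that $f(z)$ be annihilated by a nonzero differential operator in $\Q(z)[\delta]$, where $\delta=z\,d/dz$. Two classical examples with integer coefficients are
\[
\mathfrak g_r(z)=\sum_{k\ge0}\binom{2k}{k}^rz^k
\qquad\text{and}\qquad
\mathfrak t(z)=\sum_{k\ge0}\sum_{j=0}^k\binom kj^2\binom{k+j}{j}^2z^k .
\]
The first has a recurrence of order $1$ and a differential equation of order $r$. The second, which is Ap\'ery's series, has a recurrence of order $2$ and a differential equation of order $3$. Both are \emph{$p$-Lucas} for every prime $p$: one has $a(0)=1$ and $a(j+pk)\equiv a(j)a(k)\bmod p$ for $0\le j<p$ and $k\ge 0$.

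Such series are usually given by a short recurrence, while their arithmetic is governed by the differential equation. For instance, Vargas-Montoya \cite{VM} derives congruences of Lucas type from a strong Frobenius structure and maximal unipotent monodromy, with bounds proportional to the order of the minimal differential operator. The searches for integral solutions carried out in \cite{AESZ,Zagier} fix in advance both the order of the recurrence and the order of the operator. Over $\CC$ these two orders are unrelated: every hypergeometric series has a recurrence of order $1$. In this article we show that, for series with integer coefficients and a given growth rate, the first order bounds the second, and we find the exact bound.

\begin{defi}\label{def:invariants}
Let $f(z)=\sum_{k\geq 0} a(k)z^k$ be holonomic.
\begin{itemize}
\item $d(f)$ is the least order of a recurrence \eqref{eq:rec}. No condition is put on the degree.
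\item $n(f)$ is the least order of a nonzero $L\in\Q(z)[\delta]$ such that $Lf\in\Q(z)$.
\item $C(f)=\limsup_{k\to\infty}|a(k)|^{1/k}$.
\end{itemize}
\end{defi}

Thus $n(f)=0$ if and only if $f$ is rational, and the minimal operator $\mathcal M_f$ annihilating $f$ has order $n(f)$ or $n(f)+1$.

The closest earlier result comes from Dimitrov's proof of the Schinzel--Zassenhaus conjecture \cite[proof of Theorem~7]{Dimitrov}, which was prompted by work of Bell, Nguyen and Zannier \cite{BNZ}. It combines P\'olya's rationality theorem \cite{Polya} with Dubinin's bound for the capacity of a union of radial segments \cite{Dubinin}.

\begin{known}[P\'olya, Dubinin, Dimitrov]\label{th:PDD}
Let $f(z)\in\Z[[z]]$ be holonomic and not rational, with at most $s$ singular points in $\CC^\times$. Then $C(f)^s\ge4$.
\end{known}

One may always take $s=d(f)$, so that $C(f)^{d(f)}\ge4$. This inequality only separates $n(f)=0$ from $n(f)\ge1$. Bounds on the differential order are provided by the holonomy theorems of Calegari, Dimitrov and Tang \cite{CDT,CDT2}. These require an analytic continuation to a disc of conformal radius greater than $1$. For a series with integer coefficients this hypothesis forces algebraicity, so it fails for $\mathfrak t(z)$ and for $\mathfrak g_r(z)$, $r\ge2$. Our main result needs no such hypothesis. For $n\ge1$, put
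\[
\kappa(n)=\frac{(n+1)^{n+1}}{n^n}.
\]

\begin{theo}\label{th:main}
Let $f(z)\in\Z[[z]]$ be holonomic and not rational. Then
\[
C(f)^{d(f)}\ \ge\ \kappa\bigl(n(f)\bigr).
\]
For all $n,d\ge1$, equality holds with $n(f)=n$ and $d(f)=d$ for the series $\sum_{m\ge0}\binom{(n+1)m}{m}z^{dm}$.
\end{theo}

Since $\kappa(n)>\ee n$ and $\kappa(n)\ge2(n+1)$, we obtain
\begin{equation}\label{eq:order}
n(f)<C(f)^{d(f)}/\ee
\qquad\text{and}\qquad
\operatorname{ord}\mathcal M_f\le n(f)+1\le C(f)^{d(f)}/2 .
\end{equation}
Theorem~\ref{th:G} extends the inequality to all $G$-functions over number fields. Theorem~\ref{th:alg} gives a version for algebraic series, in terms of their degree and their ramification.

Theorem~\ref{th:main} does not bound the degree of the recurrence. Indeed, multiplying $a(k)$ by a polynomial in $k$ can make this degree as large as we like. The Lucas congruences remove this freedom.

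\begin{theo}\label{th:lucas}
Let $f(z)=\sum_{k\geq 0} a(k)z^k\in\Z[[z]]$ be holonomic and not rational. Put $d=d(f)$ and $C=C(f)$, and suppose that $C$ is finite. Suppose that, for infinitely many primes $p$, one has $a(pk)\equiv a(k)\bmod p$ for all $k\geq 0$. Then $a(k)$ satisfies a recurrence of order $d$ and of degree at most
\[
(d+1)\bigl(n(f)+1\bigr)\le\tfrac12(d+1)C^d .
\]
\end{theo}

The congruence hypothesis holds if $f(z)$ is $p$-Lucas for infinitely many $p$. Hence the recurrences of all such series, with $d$ and $C$ bounded, lie in one explicit space of finite dimension.

Finally, we consider operators which are MOM at zero in the sense of \cite{VM}, such as those of Calabi--Yau type. The definitions are recalled in Section~\ref{sec:CY}. The point of the next statement is that the order of the operator is arbitrary.

\begin{theo}\label{th:MOM}
Let $d\ge1$ and $R\ge1$. There are only finitely many holonomic series $f(z)=\sum_{k\geq 0} a(k)z^k\in1+z\Z[[z]]$ such that $|a(k)|\le R^k$ for all $k$, and such that $\mathcal M_f$ is MOM at zero and has degree at most $d$.
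\end{theo}

We do not prove Theorem~\ref{th:MOM} under the weaker condition $C(f)\le R$. Nor do our results say whether the operators concerned have a Frobenius structure or a geometric origin, as the Bombieri--Dwork conjecture predicts.

In Section~\ref{sec:operators} we translate the existence of a short recurrence into a property of the operator $\delta$. Section~\ref{sec:strategy} outlines the proof of Theorem~\ref{th:main}, and Section~\ref{sec:example} treats the series for which equality holds. The inequality is proved in Section~\ref{sec:proof}, assuming a determinant estimate which is established in Section~\ref{sec:cauchy}. Algebraic series are considered in Section~\ref{sec:alg}. Theorems~\ref{th:MOM} and~\ref{th:lucas} are proved in Sections~\ref{sec:CY} and~\ref{sec:lucas}.

\section{Differential operators and recurrences}\label{sec:operators}

In this section $K$ is a field of characteristic zero. For a holonomic $f\in K[[z]]$ we define $d(f)$ and $n(f)$ as above, with $K$ in place of $\Q$. The $K(z)$-vector space spanned by $1,f,\delta f,\delta^2f,\dots$ then has dimension $n(f)+1$.

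\begin{defi}
Let $W$ be a finite-dimensional $K$-subspace of $K((z))$. Its \emph{defect} is
\[
\df(W)=\dim_K\,(W+\delta W)/W .
\]
We write $\rk(W)$ for the rank of the $K[\delta]$-module generated by $W$, and we put
\[
W_N=W+zW+\cdots+z^NW,\qquad W^{(l)}=W+\delta W+\cdots+\delta^lW .
\]
\end{defi}

\begin{lem}\label{lem:defect}
Let $A$ and $B$ be finite-dimensional subspaces of $K((z))$.
\begin{enumerate}
\item $\df(zA)=\df(A)$.
\item $\df(A+B)+\df(A\cap B)\le\df(A)+\df(B)$.
\item $\df(A)\ge\rk(A)$, and $\df(A^{(l)})=\rk(A)$ for all large $l$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from $\delta(zF)=z(\delta F+F)$. For the second, we have $(A+B)^{(1)}=A^{(1)}+B^{(1)}$ and $(A\cap B)^{(1)}\subset A^{(1)}\cap B^{(1)}$, and we take dimensions.

For $l\geq 1$, the operator $\delta$ induces a surjection from $A^{(l)}/A^{(l-1)}$ onto $A^{(l+1)}/A^{(l)}$. The sequence $\df(A^{(l)})=\dim A^{(l+1)}/A^{(l)}$, $l\ge0$, is therefore non-increasing. Since $K[\delta]A$ is a finitely generated $K[\delta]$-module, we have $\dim A^{(l)}=l\rk(A)+O(1)$. The limit of the sequence is thus $\rk(A)$.
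\end{proof}

\begin{defi}\label{def:type}
Let $n,d\ge1$. A finite-dimensional subspace $W\subset K[[z]]$ is \emph{of type $(n,d)$} if:
\begin{enumerate}
\item $1\in W$;
\item $K(z)W$ is stable under $\delta$ and has dimension $n+1$ over $K(z)$;
\item $\df(W_N)\le d$ for all $N\ge0$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:W}
Let $f\in K[[z]]$ be holonomic and not rational, and put $n=n(f)$ and $d=d(f)$. Let $A$ be the $K$-span of $1,f,zf,\dots,z^df$. For all large $l$, the space $W=A^{(l)}$ is of type $(n,d)$.
\end{prop}

\begin{proof}
Note that $d\geq 1$, as $f$ is not a polynomial. The first two conditions of Definition~\ref{def:type} hold as soon as $l\ge n$.

Consider a recurrence \eqref{eq:rec} of minimal order, so that $P_0P_d\ne0$. For every $i\ge0$ it gives
\[
\sum_{j=0}^dP_j(\delta-i)\bigl(z^{i+j}f\bigr)\in K[z].
\]
Polynomials are torsion elements for the action of $K[\delta]$. Let $M$ be the $K[\delta]$-module generated by $K[z]$ and by all the $z^jf$, $j\ge0$. The relations above show that any $d$ consecutive elements $z^jf$ span $K(\delta)\otimes_{K[\delta]}M$. Hence $M$ has rank $\rho\le d$, and every finite-dimensional subspace of $M$ containing $d$ consecutive elements $z^jf$ has rank $\rho$.

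By Lemma~\ref{lem:defect}(3), $\df(W)=\rho$ for large $l$. For $N\ge1$ we have $W_N=W_{N-1}+z^NW$. The intersection $W_{N-1}\cap z^NW$ contains $z^Nf,\dots,z^{N+d-1}f$, so its defect is at least $\rho$. Lemma~\ref{lem:defect}(1) and (2) now give
\[
\df(W_N)\le\df(W_{N-1})+\rho-\rho .
\]
By induction, $\df(W_N)\le\rho\le d$.
\end{proof}

\section{Strategy of the proof of Theorem~\ref{th:main}}\label{sec:strategy}

For $x\geq 0$, let $\ell_x(F)$ denote the coefficient of $z^x$ in a series $F$. As in P\'olya's theorem, we bound a nonzero integer determinant formed with such coefficients. There are four steps.

\medskip
--- Let $W$ be of type $(n,d)$. Modulo polynomials, $W_N$ has dimension $nN+O(1)$. Shidlovskii's lemma gives a nonzero determinant $\Delta_N=\det(\ell_x(F_i))$, where the $F_i$ form a basis of this quotient and $x$ runs over nearly all the integers between $N$ and $(n+1)N$. Cauchy's estimates bound $\log|\Delta_N|$ by about $\frac12n(n+1)N^2\log C$.

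\medskip
--- The form $\ell_x$ is an eigenvector of $\delta$, in the sense that $\ell_x\circ\delta=x\ell_x$. Compressing $\delta$ to our space gives a matrix $H$ which is a bounded perturbation of a diagonal matrix with entries evenly spread over $[0,N]$. Since the defect is at most $d$, the $\ell_x$ remain eigenvectors of $H$ up to an error of rank at most $d$. This is the only use made of the recurrence.

\medskip
--- If $H$ has a well-conditioned basis of eigenvectors, the determinant is a sum of products of $d$ Cauchy determinants. By convexity of the logarithmic energy, each product is at most the $d$-th root of a single Cauchy determinant, up to a negligible factor. This saves $\frac1{2d}n(n+1)N^2\log\kappa(n)$.

\medskip
--- In general nothing is known about the eigenvectors of $H$. We multiply the perturbation by a complex parameter $t$. The previous step applies for $t$ small, and a trivial bound holds for $|t|$ up to about $\sqrt N$. The three-circles theorem carries the whole saving over to $t=1$.

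\medskip
Matrices whose rows satisfy such a relation are said to have low \emph{displacement rank}. Their link with Cauchy matrices is classical in numerical linear algebra. When $H$ is normal, Beckermann and Townsend \cite{BT} bound their singular values by Zolotarev numbers. Here we need the exact exponential rate of the determinant, without normality.

\section{A first example}\label{sec:example}

We deduce the last assertion of Theorem~\ref{th:main} from the first. Fix $n,d\ge1$ and put
\[
h(m)=\binom{(n+1)m}{m},\qquad f(z)=\sum_{m\ge0}h(m)z^{dm}.
\]
We have
\begin{equation}\label{eq:ratio}
\frac{h(m+1)}{h(m)}=\kappa(n)\prod_{i=1}^n\frac{m+i/(n+1)}{m+i/n}.
\end{equation}
Hence $d(f)\le d$ and $C(f)^d=\kappa(n)$.

Let us show that $n(f)\ge n$. Otherwise the coefficients of $f$ satisfy a recurrence of degree less than $n$. Restricting it to a suitable class modulo $d$, we find polynomials $Q_0,\dots,Q_J$ of degree less than $n$, with $Q_J\ne0$, such that
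\[
\sum_{j=0}^JQ_j(m)\,\frac{h(m+j)}{h(m)}=0 .
\]
This is an identity between rational functions of $m$, and $J\ge1$. No zero of \eqref{eq:ratio} is congruent modulo $\Z$ to one of its poles. Therefore $h(m+J)/h(m)$ has a pole at each of the $n$ points $1-J-i/n$, $1\le i\le n$. The quotients $h(m+j)/h(m)$ with $j<J$ are regular at these points. So $Q_J$ has $n$ distinct roots, a contradiction.

The function $\kappa$ is increasing and $C(f)>1$. The inequality of Theorem~\ref{th:main} thus gives
\[
\kappa(n)=C(f)^d\ge C(f)^{d(f)}\ge\kappa(n(f))\ge\kappa(n).
\]
It follows that $d(f)=d$, that $n(f)=n$, and that equality holds.

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

We use two lemmas. The first is proved in Section~\ref{sec:cauchy}. All norms are Hermitian norms or the associated operator norms.

\begin{lem}\label{lem:cauchy}
Fix integers $n,d\ge1$ and a real number $B\ge1$. Suppose that we are given, for each large integer $N$:
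\begin{itemize}
\item an integer $D$ with $|D-nN|\le B$;
\item a set $\mathcal X$ of $D$ integers contained in $[N+\sqrt N,\ (n+1)N+B\sqrt N]$;
\item a complex matrix $H=\diag(1/n,2/n,\dots,D/n)+E$ with $\|E\|\le B$;
\item a $D\times D$ complex matrix $V$ whose rows $v_x$, $x\in\mathcal X$, have norm at most $1$.
\end{itemize}
Suppose that the linear forms $v_x(x-H)$, $x\in\mathcal X$, all vanish on a common subspace of codimension at most $d$. Then
\[
\log|\det V|\le-\frac{n(n+1)}{2d}\,N^2\log\kappa(n)+o(N^2).
\]
\end{lem}

The second is Shidlovskii's zero lemma; see \cite[Chapter~3]{Shidlovskii} or \cite{BB}.

\begin{lem}[Shidlovskii]\label{lem:shid}
Let $e_0,\dots,e_n\in\CC[[z]]$ be convergent series which are linearly independent over $\CC(z)$ and span a $\CC(z)$-vector space stable under $\delta$. There is a constant $c_0$ with the following property. If $g_0,\dots,g_n$ are polynomials of degree at most $M$, not all zero, then $\sum_a g_ae_a$ vanishes at zero to order at most $(n+1)M+c_0$.
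\end{lem}

Let $K$ be a number field, and let $W\subset K[[z]]$ be a finite-dimensional subspace with a fixed basis. For each embedding $\sigma\colon K\to\CC$, let $C_\sigma(W)$ be the largest of the numbers $C(\sigma w)$, for $w$ in the basis. Let $q_k$ be the least positive integer whose product with every $\ell_j(w)$, for $j\le k$ and $w$ in the basis, is an algebraic integer. Put
\[
\tau(W)=\limsup_{k\to\infty}\frac{\log q_k}{k}.
\]
The numbers $C_\sigma(W)$ and $\tau(W)$ do not depend on the basis.

\begin{prop}\label{prop:main}
Let $W\subset K[[z]]$ be of type $(n,d)$, with $\tau(W)$ and all the $C_\sigma(W)$ finite. Then
\[
\frac1{[K:\Q]}\sum_\sigma\log C_\sigma(W)+\frac{n+2}{n+1}\,\tau(W)\ \ge\ \frac{\log\kappa(n)}{d}.
\]
\end{prop}

\begin{proof}
The implied constants below do not depend on $N$, which is supposed large.

\medskip
\textbf{First step.} \emph{A nonzero determinant.}
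The $K[z]$-module $\mathcal L=K[z]W$ is free of rank $n+1$. Its submodule $\mathcal L\cap K(z)$ is saturated, has rank $1$ and contains $1$. So $\mathcal L$ has a basis $e_0,\dots,e_n$ with $e_0=1/Q$ for some polynomial $Q$. Let $\mathcal P_M$ be the space of the sums $\sum_a g_ae_a$, where the $g_a$ are polynomials of degree less than $M$. There is an integer $c$ such that
\begin{equation}\label{eq:sandwich}
\mathcal P_{N-c}\subset W_N\subset\mathcal P_{N+c}.
\end{equation}
Put $Z_N=W_N\cap K[z]$. This space contains $1,z,\dots,z^N$. Its elements are of the form $g_0e_0$ with $\deg g_0<N+c$, so they have degree less than $N+c$. Hence
\[
D:=\dim W_N/Z_N=nN+O(1).
\]
Choose $w_1,\dots,w_n$ in the fixed basis of $W$ such that $1,w_1,\dots,w_n$ are linearly independent over $K(z)$. The series $z^jw_a$, for $0\le j\le N$ and $1\le a\le n$, are linearly independent modulo $Z_N$. We complete them to a basis $F_1,\dots,F_D$ of $W_N/Z_N$ by adding $O(1)$ series $z^jw$, with $j\le N$ and $w$ in the basis of $W$. Each $F_i$ is thus the product of a basis element of $W$ and a power $z^{j_i}$, and
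\begin{equation}\label{eq:sumj}
\sum_{i=1}^Dj_i=\tfrac12nN^2+O(N).
\end{equation}

Put $M=N+\lceil\sqrt N\rceil$ and $M'=(n+1)(M+\deg Q)+c_0$, where $c_0$ is given by Lemma~\ref{lem:shid}. The forms $\ell_x$ with $x\ge M$ vanish on $Z_N$. Conversely, let $F\in W_N$ satisfy $\ell_x(F)=0$ for $M\le x\le M'$. The series $F-\sum_{x<M}\ell_x(F)z^x$ lies in $\mathcal P_{M+\deg Q}$ and vanishes to order greater than $M'$. By Lemma~\ref{lem:shid} it is zero, so $F\in Z_N$. Consequently there is a set $\mathcal X$ of $D$ integers in $[M,M']$ such that
\[
\Delta_N=\det\bigl(\ell_x(F_i)\bigr)_{x\in\mathcal X,\ 1\le i\le D}\ne0 .
\]
The set $\mathcal X$ omits only $O(\sqrt N)$ integers of $[M,M']$. Therefore
\begin{equation}\label{eq:sumx}
\sum_{x\in\mathcal X}x=\tfrac12n(n+2)N^2+O(N^{3/2}).
\end{equation}
The number $\Delta_N\prod_{x\in\mathcal X}q_x$ is a nonzero algebraic integer. Taking its norm, we get
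\begin{equation}\label{eq:lower}
\frac1{[K:\Q]}\sum_\sigma\log|\sigma\Delta_N|\ge-\tfrac12n(n+2)N^2\tau(W)+o(N^2).
\end{equation}

\medskip
\textbf{Second step.} \emph{The compression of $\delta$.}
Fix an embedding $\sigma$. We use it to extend scalars to $\CC$ and omit it from the notation. Write $\delta e_a=\sum_b\mathcal A_{ab}e_b$ with $\mathcal A_{ab}\in\CC(z)$. Choose $C>C_\sigma(W)$ such that the circle $\Gamma=\{|z|=1/C\}$ contains no pole of the $\mathcal A_{ab}$.

We identify $\sum_a g_ae_a$ with the element $(g_a)$ of the Hilbert space $\mathcal H=L^2(\Gamma)^{n+1}$, where $\Gamma$ has total measure $1$. Then $\delta$ acts as $\Theta+\Phi$. Here $\Theta$ applies $z\,d/dz$ to each coordinate, and $\Phi$ is the multiplication by the transpose of $(\mathcal A_{ab})$. The operator $\Phi$ is bounded. The vectors $z^je_a$ are mutually orthogonal eigenvectors of $\Theta$, with eigenvalue $j$.

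Let $U$ be the orthogonal complement of $Z_N$ in $W_N$, and let $\Pi\colon\mathcal H\to U$ be the orthogonal projection. Put
\[
H=\Pi\delta|_U=\Pi\Theta|_U+\Pi\Phi|_U .
\]
The operator $\Pi\Theta|_U$ is Hermitian, and by \eqref{eq:sandwich} its spectrum lies in $[0,N+c]$. Since $Z_N$ involves only the coordinate $g_0$, the space $U$ contains the vectors $z^je_a$ with $1\le a\le n$ and $0\le j<N-c$. These account for all but $O(1)$ of the eigenvalues. The $i$-th smallest eigenvalue of $\Pi\Theta|_U$ is therefore $i/n+O(1)$. In a suitable orthonormal basis of $U$, we obtain
\[
H=\diag(1/n,\dots,D/n)+E,\qquad\|E\|=O(1).
\]

Let $U_0$ be the set of $F\in U$ such that $\delta F\in W_N$. Its codimension in $U$ is at most $\df(W_N)\le d$. For $F\in U_0$ we have $\delta F-HF\in Z_N$. Hence
\begin{equation}\label{eq:eigen}
\ell_x(HF)=\ell_x(\delta F)=x\,\ell_x(F)\qquad(F\in U_0,\ x\in\mathcal X).
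\end{equation}

\medskip
\textbf{Third step.} \emph{The upper bound.}
The series $e_a$ are holomorphic near the closed disc bounded by $\Gamma$. By Cauchy's formula there is a constant $c_1$ such that $|\ell_x(F)|\le c_1C^x\|F\|$ for all $F\in W_N$. Let $V$ be the matrix, in our orthonormal basis of $U$, whose rows are the forms $v_x=c_1^{-1}C^{-x}\ell_x$, $x\in\mathcal X$. By \eqref{eq:eigen}, it satisfies the hypotheses of Lemma~\ref{lem:cauchy} for some $B$.

For $x\in\mathcal X$ we have $\ell_x(F_i)=\ell_x(\Pi F_i)$. Moreover $\|\Pi F_i\|\le\|F_i\|=O(C^{-j_i})$. Hadamard's inequality gives
\[
\log|\Delta_N|\le\log|\det V|+\Bigl(\sum_{x\in\mathcal X}x-\sum_{i=1}^Dj_i\Bigr)\log C+O(N).
\]
Using \eqref{eq:sumj}, \eqref{eq:sumx} and Lemma~\ref{lem:cauchy}, we conclude that
\[
\log|\sigma\Delta_N|\le\tfrac12n(n+1)N^2\Bigl(\log C-\frac{\log\kappa(n)}{d}\Bigr)+o(N^2).
\]
We average this over $\sigma$, compare with \eqref{eq:lower}, and let $N$ tend to infinity. The proposition follows on letting each $C$ tend to the corresponding $C_\sigma(W)$.
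\end{proof}

For $f\in K[[z]]$, write $C_\sigma(f)$ and $\tau(f)$ for the numbers attached to the line $Kf$. A holonomic series is a \emph{$G$-function} when they are all finite.

\begin{theorem}\label{th:G}
Let $K$ be a number field, and let $f\in K[[z]]$ be a $G$-function which is not rational. Put $n=n(f)$ and $d=d(f)$. Then
\[
\frac1{[K:\Q]}\sum_\sigma\log C_\sigma(f)+\frac{n+2}{n+1}\,\tau(f)\ \ge\ \frac{\log\kappa(n)}{d}.
\]
\end{theorem}

\begin{proof}
The space $W$ of Proposition~\ref{prop:W} is spanned by $1$ and by series $\delta^i(z^jf)$. Hence $C_\sigma(W)\le C_\sigma(f)$ and $\tau(W)\le\tau(f)$. We apply Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $C(f)$ is infinite there is nothing to prove. Otherwise we apply Theorem~\ref{th:G} with $K=\Q$ and $\tau(f)=0$. The assertion about equality was obtained in Section~\ref{sec:example}.
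\end{proof}

\section{Proof of Lemma~\ref{lem:cauchy}}\label{sec:cauchy}

We start with an energy estimate. Put $L(s)=\frac12\log(1+s^2)$. For a finitely supported real measure $\mu$ on $\R$ of total mass zero, put
\[
\mathcal E(\mu)=-\iint L(s-s')\,d\mu(s)\,d\mu(s').
\]
We write $[s]$ for the Dirac mass at $s$.

\begin{lem}\label{lem:energy}
Let $D$ and $\mathcal X$ be as in Lemma~\ref{lem:cauchy}. Let $\mu_1,\dots,\mu_d$ be finitely supported real measures of total mass zero whose sum is
\[
\mu=\sum_{x\in\mathcal X}[x]-\sum_{i=1}^D[i/n].
\]
Then, with an error term which does not depend on the $\mu_\nu$,
\[
\sum_{\nu=1}^d\mathcal E(\mu_\nu)\ge\frac{n(n+1)}{d}\,N^2\log\kappa(n)+o(N^2).
\]
\end{lem}

\begin{proof}
Differentiating in $s$ shows that $L(s)=\int_0^\infty(1-\cos s\xi)\,\ee^{-\xi}\,d\xi/\xi$. For a measure $\lambda$ of total mass zero, with Fourier transform $\widehat\lambda(\xi)=\int\ee^{\ii s\xi}d\lambda(s)$, this gives
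\[
\mathcal E(\lambda)=\int_0^\infty|\widehat\lambda(\xi)|^2\,\ee^{-\xi}\,\frac{d\xi}{\xi}.
\]
By the Cauchy--Schwarz inequality, $\sum_\nu\mathcal E(\mu_\nu)\ge\mathcal E(\mu)/d$.

For fixed $\xi>0$, the Riemann sums $N^{-1}\widehat\mu(\xi/N)$ converge to
\[
\int_1^{n+1}\ee^{\ii s\xi}\,ds-n\int_0^1\ee^{\ii s\xi}\,ds=\frac{\ee^{\ii(n+1)\xi}-(n+1)\ee^{\ii\xi}+n}{\ii\xi}.
\]
We replace $\xi$ by $\xi/N$ in the integral for $\mathcal E(\mu)$ and apply Fatou's lemma. We find that $\liminf N^{-2}\mathcal E(\mu)$ is at least
\[
I=\int_0^\infty\bigl|\ee^{\ii(n+1)\xi}-(n+1)\ee^{\ii\xi}+n\bigr|^2\,\frac{d\xi}{\xi^3}.
\]
The squared modulus equals $\sum_{j=1}^3\beta_j(1-\cos\alpha_j\xi)$, where
\[
(\alpha_1,\alpha_2,\alpha_3)=(1,\,n,\,n+1),\qquad(\beta_1,\beta_2,\beta_3)=\bigl(2n(n+1),\,2(n+1),\,-2n\bigr).
\]
As $\eta\to0$, we have $\int_\eta^\infty(1-\cos\alpha\xi)\,\xi^{-3}d\xi=\alpha^2\bigl(c_2-\frac12\log(\alpha\eta)\bigr)+o(1)$, with an absolute constant $c_2$. Since $\sum_j\beta_j\alpha_j^2=0$, it follows that
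\begin{align*}
I=-\tfrac12\sum_j\beta_j\alpha_j^2\log\alpha_j&=n(n+1)^2\log(n+1)-n^2(n+1)\log n\\
&=n(n+1)\log\kappa(n).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
Put $\Lambda=\diag(1/n,\dots,D/n)$ and $\gamma=\frac{n(n+1)}{2d}\log\kappa(n)$. The implied constants depend only on $n$, $d$ and $B$.

\medskip
\textbf{First step.} \emph{A deformation of $V$.}
Choose a $d\times D$ matrix $G$ with orthonormal rows, whose kernel is contained in the given subspace. Then
\[
v_x(x-H)=b_xG
\]
for a row vector $b_x\in\CC^d$, and $\|b_x\|=O(N)$. For $t\in\CC$, put $H_t=\Lambda+tE$. Let $V(t)$ be the matrix with rows $b_xG(x-H_t)^{-1}$, so that $V(1)=V$.

Every $x\in\mathcal X$ is at distance at least $\sqrt N-B$ from the spectrum of $\Lambda$. Put $T=\sqrt N/(2B)$. For $N$ large and $|t|\le T$, the matrix $x-H_t$ is invertible and its inverse has norm at most $1$. So $\varphi(t)=\det V(t)$ is holomorphic on this closed disc, and Hadamard's inequality gives
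\begin{equation}\label{eq:big}
\log|\varphi(t)|\le O(N\log N)\qquad(|t|\le T).
\end{equation}

\medskip
\textbf{Second step.} \emph{Small values of $t$.}
Put $\varepsilon=1/(4nB)$ and let $|t|\le\varepsilon$. On each circle $|s-i/n|=1/(2n)$ we have $\|(s-\Lambda)^{-1}\|=2n$. As $\|tE\|\le1/(4n)$, it follows that $\|(s-H_t)^{-1}\|\le4n$ there. The spectral projection $\pi_i$ of $H_t$ attached to this circle thus has norm at most $2$. By continuity in $t$, it has rank $1$. Hence $H_t$ has $D$ simple eigenvalues $y_1,\dots,y_D$, with $|y_i-i/n|<1/(2n)$.

Write $\pi_i=u_iu_i'$, where $u_i$ is a column of norm $1$ and $u_i'$ is a row of norm at most $2$. Put $g_i=Gu_i\in\CC^d$, so that $\|g_i\|\le1$. The row of index $x$ of $V(t)$ is $\sum_i b_xg_i(x-y_i)^{-1}u_i'$. Therefore
\begin{equation}\label{eq:cauchylike}
|\varphi(t)|\le2^D\,\Bigl|\det\Bigl(\sum_{\nu=1}^d\frac{b_{x,\nu}\,g_{i,\nu}}{x-y_i}\Bigr)_{x,i}\Bigr|.
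\end{equation}
Expand this determinant as a sum over bijections from $\mathcal X$ to $\{1,\dots,D\}$, and choose a value of $\nu$ in each factor. Grouping the terms, we obtain
\begin{equation}\label{eq:expand}
\sum\pm\prod_{\nu=1}^d\Bigl(\prod_{x\in\mathcal X_\nu}b_{x,\nu}\prod_{i\in\mathcal I_\nu}g_{i,\nu}\Bigr)\mathcal C_\nu,
\qquad
\mathcal C_\nu=\det\Bigl(\frac1{x-y_i}\Bigr)_{x\in\mathcal X_\nu,\,i\in\mathcal I_\nu}.
\end{equation}
The sum runs over the partitions $\mathcal X=\bigsqcup_\nu\mathcal X_\nu$ and $\{1,\dots,D\}=\bigsqcup_\nu\mathcal I_\nu$ with $|\mathcal X_\nu|=|\mathcal I_\nu|$, empty parts being allowed. It has at most $d^{2D}$ terms.

By Cauchy's determinant formula,
\[
\log|\mathcal C_\nu|=\sum_{x<x'}\log|x-x'|+\sum_{i<i'}\log|y_i-y_{i'}|-\sum_{x,i}\log|x-y_i|,
\]
where $x,x'\in\mathcal X_\nu$ and $i,i'\in\mathcal I_\nu$. We have
\begin{align*}
\log|x-x'|&\le L(x-x'),\\
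\log|y_i-y_{i'}|&\le L\bigl((i-i')/n\bigr)+O\bigl(|i-i'|^{-1}\bigr),\\
\log|x-y_i|&=L(x-i/n)+O(N^{-1/2}).
\end{align*}
Put $\mu_\nu=\sum_{x\in\mathcal X_\nu}[x]-\sum_{i\in\mathcal I_\nu}[i/n]$. Since $L(0)=0$, these estimates give
\[
\log|\mathcal C_\nu|\le-\tfrac12\mathcal E(\mu_\nu)+O(N^{3/2}).
\]
By Lemma~\ref{lem:energy}, $\sum_\nu\log|\mathcal C_\nu|\le-\gamma N^2+o(N^2)$, uniformly in the partitions and in $t$. The number of terms and the remaining factors in \eqref{eq:cauchylike} and \eqref{eq:expand} contribute at most $\ee^{O(N\log N)}$. Hence
\begin{equation}\label{eq:small}
\log|\varphi(t)|\le-\gamma N^2+o(N^2)\qquad(|t|\le\varepsilon).
\end{equation}

\medskip
\textbf{Third step.} \emph{The value $t=1$.}
Put $\theta=\log(1/\varepsilon)/\log(T/\varepsilon)$. By \eqref{eq:big}, \eqref{eq:small} and Hadamard's three-circles theorem,
\[
\log|\varphi(1)|\le(1-\theta)\bigl(-\gamma N^2+o(N^2)\bigr)+O(N\log N).
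\]
Since $\theta$ tends to $0$ as $N$ tends to infinity, the lemma follows.
\end{proof}

\section{Algebraic series}\label{sec:alg}

Let $f(z)\in\Z[[z]]$ be algebraic of degree $m\ge2$ over $\Q(z)$. Let $Y$ be the smooth projective curve with function field $\Q(z,f)$. It is geometrically connected, because this field is contained in $\Q((z))$. Let $\mathcal R$ be the part of the ramification divisor of $z\colon Y\to\mathbb P^1$ which lies above $\mathbb P^1\setminus\{0,\infty\}$. It is not zero: otherwise $z$ would be totally ramified above $0$, whereas $f$ defines an unramified point there.

\begin{theorem}\label{th:alg}
With this notation, $C(f)^{\deg\mathcal R}\ge m^m/(m-1)^{m-1}$.
\end{theorem}

\begin{proof}
Let $\mathcal D$ be the divisor of poles of $z$, and let $\mathcal V_j=H^0(Y,j\mathcal D)$. We have $\mathcal V_j\cap z\mathcal V_j=z\mathcal V_{j-1}$. By the Riemann--Roch theorem, $\dim\mathcal V_j$ is an affine function of $j$ for large $j$. Comparing dimensions, we get $\mathcal V_j+z\mathcal V_j=\mathcal V_{j+1}$ for large $j$.

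Take $W=\mathcal V_j$ with $j$ large, so that $\Q(z)W=\Q(z,f)$ and $W_N=\mathcal V_{j+N}$. The form $dz/z$ has simple poles above $0$ and $\infty$, and its divisor of zeros is $\mathcal R$. Hence $\delta$ maps $W_N$ into $H^0(Y,(j+N)\mathcal D+\mathcal R)$. So $W$ is of type $(m-1,\deg\mathcal R)$.

Every $w\in W$ is integral over $\Q[z]$. A nonzero integer multiple of $w$ is therefore integral over $\Z[z]$. It lies in the fraction field of the integrally closed ring $\Z[[z]]$, hence in $\Z[[z]]$. Thus $\tau(W)=0$. Likewise, $w$ is meromorphic and locally bounded in the disc of convergence of $f$, so $C(w)\le C(f)$. We conclude by Proposition~\ref{prop:main}.
\end{proof}

\begin{rem}
Let $\alpha_1,\dots,\alpha_s$ be the conjugates of an algebraic integer. Dimitrov \cite{Dimitrov} observed that $\prod_i\bigl((1-\alpha_i^2z)(1-\alpha_i^4z)\bigr)^{1/2}$ lies in $\Z[[z]]$. When this series is not rational, Theorem~\ref{th:alg} applies with $m=2$ and $\deg\mathcal R\le2s$. It returns his bound $\max_i|\alpha_i|\ge2^{1/(4s)}$, without the use of Dubinin's theorem.
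\end{rem}

\section{Calabi--Yau equations}\label{sec:CY}

A nonzero operator of order $\nu$ in $\Q(z)[\delta]$ can be multiplied on the left by a rational function so that its coefficients become coprime polynomials. The largest degree of these polynomials is the \emph{degree} of the operator. Following \cite{VM}, we call the operator \emph{MOM at zero} if it is Fuchsian and all its exponents at zero are equal to zero. An operator which is MOM at zero and has degree at most $d$ can thus be written
\begin{equation}\label{eq:MOM}
\delta^\nu+zQ_1(\delta)+\cdots+z^dQ_d(\delta),\qquad\deg Q_j\le\nu .
\end{equation}
The operators of Calabi--Yau type tabulated in \cite{AESZ} have this form.

\begin{proof}[Proof of Theorem~\ref{th:MOM}]
Let $f$ be as in the statement, and write $\mathcal M_f$ in the form \eqref{eq:MOM}. With the convention $a(k)=0$ for $k<0$, we have
\begin{equation}\label{eq:MOMrec}
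k^\nu a(k)=-\sum_{j=1}^dQ_j(k-j)\,a(k-j)\qquad(k\ge1).
\end{equation}
Thus $d(f)\le d$, and $C(f)\le R$ by hypothesis. If $f$ is rational, then $\nu=1$. Otherwise \eqref{eq:order} gives $\nu\le R^d/2$. We may therefore fix $\nu$.

Let $\mathbf u$ be the tuple of the coefficients of $Q_1,\dots,Q_d$. By \eqref{eq:MOMrec}, we have $a(k)=A_k(\mathbf u)$, where $A_k$ is a polynomial with rational coefficients depending only on $k$, $\nu$ and $d$. In the Noetherian ring $\Q[\mathbf u,\mathbf u']$, the ideal generated by all the $A_k(\mathbf u)-A_k(\mathbf u')$ is generated by those with $k\le k_0$, for some $k_0$. Hence $f$ is determined by the integers $a(0),\dots,a(k_0)$, which are bounded by $R^{k_0}$ in absolute value.
\end{proof}

\section{Lucas congruences}\label{sec:lucas}

We now prove Theorem~\ref{th:lucas}. We use the same spaces $W_N$ and an analogue of relation \eqref{eq:eigen}, this time over $\Z_p$. Put $n=n(f)$ and $m_0=(d+1)(n+1)$, and let $a(k)=0$ for $k<0$. The theorem follows from a lemma in which no congruence is assumed.

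\begin{lem}\label{lem:section}
Let $f\in\Z[[z]]$ be holonomic and not rational, with $C(f)$ finite. For every sufficiently large prime $p$, there are polynomials $Q_0,\dots,Q_d\in\F_p[X]$ of degree at most $m_0$, not all zero, such that
\[
\sum_{j=0}^dQ_j(k)\,a(pk-pj)=0\quad\text{in $\F_p$, for all $k\ge0$.}
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th:lucas}]
Consider the integer sequences $(k^ia(k-j))_{k\ge0}$, for $0\le i\le m_0$ and $0\le j\le d$. By Lemma~\ref{lem:section} and the hypothesis, they are linearly dependent modulo infinitely many primes. Every maximal minor of the matrix which they form is thus divisible by infinitely many primes, and so is zero. Hence they are linearly dependent over $\Q$, which gives the required recurrence. Finally, $m_0\le(d+1)C^d/2$ by \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:section}]
\textbf{First step.} \emph{A good basis.}
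The series $f$ is a $G$-function. By the theorems of Chudnovsky and Katz, the minimal operator of a $G$-function is Fuchsian; see \cite[\S3]{Andre}. Let $\mathcal O$ be the local ring of $\Q[z]$ at zero, and let $\nu$ be the order of $\mathcal M_f$. By Fuchs' criterion, the $\mathcal O$-module generated by $1,f,\dots,\delta^{\nu-1}f$ is stable under $\delta$. Take $W=A^{(l)}$ as in Proposition~\ref{prop:W}, with $l\ge\nu$. This module is then $\mathcal OW$.

The space $W$ generates a vector bundle $\mathcal F$ of rank $n+1$ on $\mathbb P^1_\Q$, with generic fibre $\Q(z)W$. By Serre's vanishing theorem, $W_N=H^0(\mathbb P^1,\mathcal F(N\infty))$ for large $N$. By the Birkhoff--Grothendieck theorem, $\mathcal F$ is a direct sum of line bundles, of degrees $s_0,\dots,s_n\ge0$. Hence $\Q[z]W$ has a basis $e_0,\dots,e_n$ such that, for large $N$, the space $W_N$ has the basis
\begin{equation}\label{eq:box}
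z^je_a\qquad(0\le a\le n,\quad0\le j\le N+s_a).
\end{equation}
We have $\delta e_a=\sum_b\mathcal A_{ab}e_b$ with $\mathcal A_{ab}\in\mathcal O$. We take $p$ so large that the $e_a$ and the $\mathcal A_{ab}$ lie in $\Z_p[[z]]$, that $f\in\sum_a\Z_p[z]e_a$, and that \eqref{eq:box} is a basis of $W_N$ for all $N\ge p$.

\medskip
\textbf{Second step.} \emph{The compression of $\delta$.}
Let $N$ be an integer with $pd\le N<p(d+1)$, to be chosen below. Let $\mathcal T$ be the $\Z_p$-module with basis \eqref{eq:box}. It contains $z^{pj}f$ for $0\le j\le d$. Define an endomorphism $H$ of $\mathcal T$ as follows: apply $\delta$, expand the coordinates on $e_0,\dots,e_n$ as power series, and delete the terms which do not occur in \eqref{eq:box}.

Let $\mathcal T_0$ be the set of $F\in\mathcal T$ such that $\delta F\in W_N\otimes\Q_p$. The quotient $\mathcal T/\mathcal T_0$ is free of rank at most $d$. Choose a map $G\colon\mathcal T\to\Z_p^d$ which identifies this quotient with a direct summand. On $\mathcal T_0$ we have $H=\delta$. For every $x\ge0$ there is therefore a row vector $b_x\in\Z_p^d$ such that
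\begin{equation}\label{eq:padic}
\ell_x\circ(H-x)=b_xG .
\end{equation}

When the basis \eqref{eq:box} is ordered by $j$, the matrix of $H$ is block triangular. For $j\le N$, the diagonal block is $j+\mathcal A(0)$, up to transposition. For $j=N+i$ with $1\le i\le\max_a s_a$, it is the principal submatrix of $N+i+\mathcal A(0)$ on the indices $a$ with $s_a\ge i$. The product of the determinants of these last blocks is a monic polynomial in $N$ which does not depend on $p$. For large $p$, we can thus choose $N$ so that these blocks are invertible modulo $p$.

The integers $0,\dots,N$ meet each class modulo $p$ at most $d+1$ times. It follows that $0$ is an eigenvalue of $H\bmod p$ of algebraic multiplicity $m\le m_0$. By Hensel's lemma, there is an $H$-stable decomposition $\mathcal T=\mathcal T'\oplus\mathcal T''$ in which $\mathcal T'$ has rank $m$ and $H$ is invertible on $\mathcal T''$.

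\medskip
\textbf{Third step.} \emph{Reduction to $m+d$ unknowns.}
For $k\ge0$, put
\[
v_k=\bigl(\ell_{pk}|_{\mathcal T'},\ b_{pk}\bigr)\in\operatorname{Hom}(\mathcal T',\Z_p)\oplus\Z_p^d\simeq\Z_p^{m+d}.
\]
By \eqref{eq:padic}, the restriction of $\ell_{pk}$ to $\mathcal T''$ is congruent to $b_{pk}GH^{-1}$ modulo $p$. Hence there are linear forms $\phi_0,\dots,\phi_d$ on $\F_p^{m+d}$, independent of $k$, such that
\begin{equation}\label{eq:phi}
a(pk-pj)=\ell_{pk}(z^{pj}f)\equiv\phi_j(v_k)\bmod p .
\end{equation}

Let $t_1,\dots,t_m$ be a basis of $\mathcal T'$. Consider the linear forms
\[
\psi_i(X)\colon(\ell,b)\longmapsto\ell\bigl((H-pX)t_i\bigr)-bGt_i\qquad(1\le i\le m).
\]
Their coefficients are polynomials of degree at most $1$ in $X$. They are linearly independent over $\Q_p(X)$, because $\det(H|_{\mathcal T'}-pX)\ne0$. By \eqref{eq:padic}, the form $\psi_i(k)$ vanishes at $v_k$.

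Divide $\psi_1(X)\wedge\cdots\wedge\psi_m(X)$ by the largest power of $p$ which divides all its coefficients, and reduce modulo $p$. We obtain a nonzero alternating $m$-form $\omega(X)$ on $\F_p^{m+d}$, whose coefficients are polynomials of degree at most $m$. For every $k\ge0$, the contraction of $\omega(k)$ with $v_k$ is zero.

\medskip
\textbf{Fourth step.} \emph{Elimination.}
The form $\omega\wedge\phi_0\wedge\cdots\wedge\phi_d$ has degree $m+d+1$, so it is zero. Let $s\le d$ be the least index such that $\omega\wedge\phi_0\wedge\cdots\wedge\phi_s=0$. We evaluate this identity at $X=k$ and contract it with $v_k$. This gives
\[
\sum_{j=0}^s(-1)^j\phi_j(v_k)\ \omega(k)\wedge\phi_0\wedge\cdots\wedge\widehat{\phi_j}\wedge\cdots\wedge\phi_s=0 ,
\]
where the hat marks an omitted factor. By the choice of $s$, the form $\omega(X)\wedge\phi_0\wedge\cdots\wedge\phi_{s-1}$ has a coordinate which is a nonzero polynomial. Taking that coordinate in the last identity and using \eqref{eq:phi}, we obtain the required relation, with $Q_s\ne0$ and $\deg Q_j\le m\le m_0$.
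\end{proof}

\end{document}
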